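\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\renewcommand{\baselinestretch}{1.15}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof: }}

\title{Degrees of Projective Varieties with Large Fundamental Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\footnotetext{Mathematics Subject Classification: 14E25, 14F35, 14N05, 32Q30.}

\begin{abstract}
We show that an $n$-dimensional projective variety with generically large
fundamental group has degree at least $\binom{2n+1}{n}$ in every projective
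embedding. The variety may be singular, and the group is arbitrary. This is
the top case of a lower bound for the degree in terms of the
$\Gamma$-dimension. We also determine the smooth varieties attaining
$\binom{2n+1}{n}$, which extends the theorem of Barth and Van de Ven on
abelian varieties.
\end{abstract}

\section{Introduction}

Let $X\subset\p^N$ be an irreducible complex projective variety, of dimension
$n\geq 1$ and degree $d$. By the theorems of Barth and Larsen ($X$ smooth) and
of Fulton, Hansen and Deligne ($X$ arbitrary), $X$ is simply connected if
$N<2n$ (see \cite{Ba}, \cite{FL}). For abelian varieties, Van de Ven
\cite{VdV} settled the next case.

\begin{thm}\label{vdv}
An $n$-dimensional abelian variety embedded in $\p^{2n}$ has degree
$\binom{2n+1}{n}$, and this forces $n\leq 2$.
\end{thm}

Debarre, Hulek and Spandaw \cite{DHS} then asked how few sections a very ample
line bundle $L$ on an abelian variety can have, and Iyer \cite{Iy} excluded
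the type $(1,\dots,1,2n+2)$ for $n\geq 3$. Since $d=n!\,h^0(L)$, theirs is the
problem of finding the least degree of an embedding. All of this work uses the
group law. We ask how large the degree must be on account of the fundamental
group alone. The Barth--Larsen theorem and a result of Ionescu \cite{Io} give
the following.

\begin{thm}\label{ion}
If $X$ is smooth and not simply connected, then $d\geq 2n+1$.
\end{thm}

We know of no earlier bound which is better than linear in $n$, even for smooth
varieties of maximal Albanese dimension. Under a nefness hypothesis on the
cotangent bundle, Ein, Ilic and Lazarsfeld \cite{EIL} proved
$d\geq 2^{[\sqrt n]}$. That hypothesis can already fail for smooth finite
covers of abelian varieties (see \cite{Wa}).

Let $\tX$ be the universal covering of $X$. Let $\gamma(X)$ be the largest
integer $m$ with the following property: there is a smooth point $\tx\in\tX$
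such that every compact irreducible analytic subset of $\tX$ through $\tx$ has
dimension at most $n-m$. For normal $X$, this is the $\Gamma$-dimension of
Campana \cite{Ca}, or the dimension of the Shafarevich variety of Koll\'ar
\cite{Ko}. The fundamental group is {\em generically large} if $\gamma(X)=n$.

Our main result is

\begin{thm}\label{main}
Let $X\subset\p^N$ be an irreducible variety, possibly singular, of dimension
$n$ and degree $d$, and let $m=\gamma(X)$. Then
$$d\ \geq\ \binom{n}{m}+\binom{n+1}{m}+\dots+\binom{n+m}{m}.$$
In particular, $d\geq\binom{2n+1}{n}$ if the fundamental group of $X$ is
generically large.
\end{thm}

So the number found by Van de Ven is a lower bound for all varieties with
generically large fundamental group. No linearity or residual finiteness of
the group is assumed. For $m=1$ the bound is $2n+1$, which is attained for
every $n$. For each fixed $m$, its order of growth $n^m$ is optimal (see
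\ref{ex}).

\begin{cor}\label{cor}
a) Suppose that $X$ has a generically finite morphism to an abelian variety,
or that $\tX$ is Stein, or that $\tX$ is contractible. Then
$$d\geq\binom{2n+1}{n}\geq \frac{4^n}{\sqrt{n+1}}.$$
b) Every $X$ satisfies $\gamma(X)\leq\log_3 d$, and $\gamma(X)\leq 1$ if
$d\leq 3n(n+1)/2$. The same bounds hold for the dimension of the image of any
morphism from $X$ to an abelian variety.
\end{cor}

We also treat the case of equality. This extends the second assertion of
\ref{vdv}.

\begin{thm}\label{eq}
Suppose $X$ is smooth, with generically large fundamental group. Then
$d=\binom{2n+1}{n}$ if and only if $X$ is a plane cubic, or an abelian or
bielliptic surface of degree $10$ in a $\p^4$.
\end{thm}

The proof of \ref{main} counts sections on a thickened diagonal in the join of
$X$ with itself. The degree of the join bounds their number from above, and
Poincar\'e series on $\tX\times\tX$ bound it from below. Several ingredients
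are borrowed. The passage to the join is familiar from the connectedness
theorem \cite{FL}. Napier and Ramachandran \cite{NR} compared $L^2$ sections on
a covering with sections on a formal neighbourhood, in order to bound the index
of a subgroup. For Poincar\'e series and for local positivity on coverings, see
\cite{Ko} and \cite{DD}. Counting sections by their leading monomials is the
method of Okounkov (see \cite{LM}).

\section{Proof of \ref{main}}

We may assume $m\geq 1$. Put $r=n-m$, $H=\cO_X(1)$ and $\Gamma=\pi_1(X)$. Fix a
point $\tx$ as in the definition of $\gamma(X)$, and let $x\in X$ be its image.
Fix a linear form $z_0$ with $z_0(x)\neq 0$, and use it to trivialise $H$ near
$x$.

Let $J\subset\p^{2N+1}$ be the join, i.e. the set of points $(v:w)$ with $v$
and $w$ in the affine cone over $X$. It is irreducible, of dimension $2n+1$ and
degree $d^2$. Let $\cI\subset\cO_J$ be the ideal generated by the coordinates
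of $w-v$. It defines a copy $\Delta$ of $X$. Put
$$\ell(k)=h^0\big(J,\cO_J(k)\otimes\cO_J/\cI^k\big).$$

\begin{lemma}\label{upper}
$\displaystyle \ell(k)\leq d^2\,\frac{k^{2n+1}}{(2n+1)!}+O(k^{2n})$.
\end{lemma}

\pf We have $\ell(k)\leq h^0(\cO_J(k))+h^1(\cI^k(k))$. Let $J'\to J$ be the
blow-up of $\cI$, with exceptional divisor $E$. Since $\cI(1)$ is globally
generated, so is the line bundle $M=\cO_{J'}(1)(-E)$. For large $k$ we have
$H^1(J,\cI^k(k))=H^1(J',M^k)$, by \cite[5.4.24]{La}. As $M$ is nef, this space
has dimension $O(k^{2n})$, by \cite[1.4.40]{La}. $\Box$

\medskip
For smooth $X$, this is a form of the classical double point inequality. The
rest of the proof bounds $\ell(k)$ from below.

For integers $a,b\geq 0$, let $S_{a,b}$ be the space of germs, along the whole
diagonal of $X\times X$, of holomorphic sections of $H^a\boxtimes H^b$. An
element of $S_{a,b}$ is a function of $(v,w)$, homogeneous of bidegree $(a,b)$.
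So it gives a holomorphic section of $\cO_J(a+b)$ near $\Delta$. If $a+b=k$,
then by GAGA it gives a global section of $\cO_J(k)\otimes\cO_J/\cI^k$.

We construct elements of $S_{a,b}$ from the covering. Let $\rho:X'\to X$ be a
projective resolution which is an isomorphism over the smooth locus, and put
$Y=\tX\times_X X'$. This is a manifold, possibly disconnected, on which
$\Gamma$ acts freely with quotient $X'$. The map $Y\to\tX$ is proper, and it is
an isomorphism near the point $y_0$ over $\tx$. Line bundles and smooth metrics
on $Y$ will always be pulled back from $X'$. By the mean value inequality, an
$L^2$ holomorphic section $s$ on $Y$ satisfies
\begin{equation}\label{mean}
\sum_{g\in\Gamma}\ \sup_{gK}|s|^2<\infty\qquad\mbox{for every compact }
K\subset Y.
\end{equation}
In particular, $s$ is bounded and tends to $0$ at infinity. The next lemma is a
standard application of $L^2$ estimates.

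\begin{lemma}\label{hor}
Let $A$ and $B$ be line bundles on $X'$, with $A$ ample. Let $f_1,\dots,f_l$ be
bounded holomorphic sections of $B$ on $Y$, and let $y$ be an isolated point of
their common zero set. Let $\psi$ be the germ at $y$ of a holomorphic section
of $K_{X'}\otimes A\otimes B^n$. Then this bundle has an $L^2$ holomorphic
section on $Y$ which is congruent to $\psi$ modulo $(f_1,\dots,f_l)$ at $y$,
and which vanishes at the other common zeros.
\end{lemma}

\pf We work on the component of $Y$ containing $y$, and take the zero section
on the others. A positively curved metric on $A$ gives a complete K\"ahler
metric on this component. Put $|f|^2=\sum|f_i|^2$. The weight $|f|^{-2n}$
defines a singular metric on $B^n$ with semipositive curvature.

Let $\chi$ be a cut-off function, equal to $1$ near $y$, whose support contains
no other common zero. By the theorem of H\"ormander and Demailly
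\cite[Th\'eor\`eme 5.1]{De}, the equation
$\bar\partial\theta=\bar\partial(\chi\psi)$ has a solution with
$\int|\theta|^2|f|^{-2n}<\infty$. As $|f|$ is bounded, the holomorphic section
$\chi\psi-\theta$ is $L^2$. Near each common zero, $\theta$ is holomorphic, and
the integrability forces it to vanish there. At $y$, it lies in the multiplier
ideal of $(f_1,\dots,f_l)^n$. Since $n=\dim Y$, this multiplier ideal is
contained in $(f_1,\dots,f_l)$, by Skoda's theorem \cite[9.6.21]{La}. $\Box$

\begin{lemma}\label{poin}
There are linear forms $z_1,\dots,z_r$ vanishing at $x$, and an integer
$c\geq0$, with the following properties.

a) The $z_j$ are part of a system of local coordinates of $X$ at $x$. Their
zero set $T\subset X$ is irreducible, of dimension $m$ and degree $d$.

b) For every $\mu\geq 1$, restriction to $\{x\}\times T$ gives a surjection
$S_{c,c}\to\cO_{T,x}/\fm^\mu$.
\end{lemma}

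The point is that $c$ does not depend on $\mu$.

\medskip
\pf Choose a very ample $A$ on $X'$ such that $B=K_{X'}\otimes A^{n+1}$ is very
ample and $B\otimes\rho^*H^{-1}$ is globally generated. Let $\cH$ be the
Hilbert space of $L^2$ holomorphic sections of $B$ on $Y$. Applying \ref{hor}
to sections of $A$ which cut out a single point of $X'$, we see that $\cH$ has
no base point. The group $\Gamma$ acts unitarily on $\cH$, and $Y/\Gamma$ is
compact. Hence there is a constant $C$ such that, for each $y\in Y$, some
$s\in\cH$ has $\|s\|\leq C$ and $|s(y)|\geq 1$.

Let $\cH_\mu\subset\cH$ consist of the sections vanishing to order at least
$\mu$ at $y_0$, and let $Z_\mu$ be their common zero set. The subspace
$\cH_\mu$ is closed and of finite codimension. Let $\{\varphi_i\}$ be an
orthonormal basis of its orthogonal complement. At a point $y\in Z_\mu$, every
$s\in\cH$ satisfies $s(y)=\sum\langle s,\varphi_i\rangle\varphi_i(y)$.
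Therefore
$$1\leq C^2\sum_i|\varphi_i(y)|^2\qquad\mbox{for all }y\in Z_\mu.$$
This finite sum tends to $0$ at infinity, so $Z_\mu$ is compact. By the choice
of $\tx$, its dimension at $y_0$ is at most $r$.

Now take very general linear forms $z_1,\dots,z_r$ vanishing at $x$. They are
part of a system of local coordinates, and for every $\mu$ the point $y_0$ is
isolated in $Z_\mu\cap\{z_1=\dots=z_r=0\}$. Since $m\geq 1$, the variety $X$ is
not a linear space. So its projection from the smooth point $x$ has an image of
dimension $n>r$. By Bertini's theorem \cite[3.3.1]{La}, $T$ is irreducible. The
intersection is transversal at $x$, so $T$ has dimension $m$ and degree $d$.
This proves a).

Put $L=K_{X'}\otimes A\otimes B^n$. We apply \ref{hor} twice more. First take
sections of $B$ which cut out $x$ on $X'$. This gives an $L^2$ section $s$ of
$L$ with $s(y_0)\neq 0$ and $s(gy_0)=0$ for all $g\neq 1$. Next take finitely
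many elements of $\cH_\mu$ which define $Z_\mu$ near $y_0$, together with the
products of the $z_j$ with a section of $B\otimes\rho^*H^{-1}$ not vanishing at
$x$. They have an isolated common zero at $y_0$, and they lie in the ideal
$\fm^\mu+(z_1,\dots,z_r)$. This gives an $L^2$ section $t$ of $L$ with any
prescribed class in $\cO_{T,x}/\fm^\mu$.

To pass from $Y$ to $\tX$, choose $c$ and a section $\tau$ of
$\rho^*H^c\otimes L^{-1}$ on $X'$ such that $\tau(x)\neq 0$ and
$\tau\cdot\rho_*L\subset H^c$. For instance, multiply a section of a high twist
of $\rho_*L^{-1}$ by a section of a high twist of the annihilator of
$\rho_*\cO_{X'}/\cO_X$, both nonzero at $x$. This choice is independent of
$\mu$. Then $\tau s$ and $\tau t$ are holomorphic sections of $H^c$ on $\tX$.
Consider the series
$$P(x_1,x_2)=\sum_{g\in\Gamma}(\tau s)(gx_1)\otimes(\tau t)(gx_2).$$
By (\ref{mean}) and the Cauchy--Schwarz inequality, it converges locally
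uniformly on the reduced space $\tX\times\tX$. So it is a holomorphic section
of $H^c\boxtimes H^c$ on the quotient $(\tX\times\tX)/\Gamma$ by the diagonal
action. This quotient is a covering of $X\times X$, and the covering map
identifies suitable neighbourhoods of the two diagonals. Hence $P\in S_{c,c}$.
Finally, $P(\tx,\cdot)$ is a nonzero constant multiple of $\tau t$. This proves
b). $\Box$

\medskip
Choose linear forms $u_1,\dots,u_m$ vanishing at $x$, so that $(u,z)$ are local
coordinates on $X$. Write $(u',z')$ for the same coordinates on the second
factor of $X\times X$. Then $u$ and $\xi=u'-u$ are local coordinates on
$T\times T$ at $(x,x)$. For $F\in S_{a,b}$, let $\bar F\in\C\{u,\xi\}$ be its
restriction to $T\times T$. Put
$$N_{a,b}(i)=\dim\ \mathrm{Image}\big(S_{a,b}\longrightarrow
\C\{u,\xi\}/(\xi)^i\big).$$
This is finite, because the map factors through the sections on an
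infinitesimal neighbourhood of the diagonal.

Lemma \ref{poin} gives a lower bound for $N_{a,c}(i)$. The next lemma uses the
symmetry of $X\times X$ to carry this bound over to the other bidegrees.

\begin{lemma}\label{transfer}
Let $\eps>0$. For all large $k$, we have
$$N_{a,b}(i)\ \geq\ d\,\frac{(a+b)^m}{m!}\,\frac{i^m}{m!}-\eps k^{2m}$$
whenever $a,b\geq\eps k$, $a+b\leq k$ and $0\leq i\leq k$.
\end{lemma}

\pf Let $h(e)$ be the Hilbert function of $T$, so that $h(e)\sim d\,e^m/m!$. By
\ref{poin}, for each $q\in\N^m$ there is $P_q\in S_{c,c}$ with
$$\bar P_q(0,\xi)=\xi^q+(\mbox{terms of higher degree}).$$
The $\bar P_q$ with $|q|<i$ form a basis of the free $\C\{u\}$-module
$\C\{u,\xi\}/(\xi)^i$. Multiplying them by forms of degree $e$ on the first
factor, we get
\begin{equation}\label{edge}
N_{e+c,c}(i)\ \geq\ h(e)\binom{i+m-1}{m}\ \geq\ h(e)\,\frac{i^m}{m!}.
\end{equation}

Order the monomials $\xi^qu^p$ first by $|q|$, and then lexicographically. For
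$\bar F\neq 0$, let $\nu(F)=(q,p)\in\N^{2m}$ be the exponent of the least
monomial of $\bar F$. Let $\Sigma_{a,b}$ be the set of these exponents, for
$F\in S_{a,b}$. By Gaussian elimination,
$$N_{a,b}(i)=\mathrm{Card}\,\{(q,p)\in\Sigma_{a,b}:|q|<i\}.$$
We have $\nu(FG)=\nu(F)+\nu(G)$. The functions $1$, $u_l$ and $\xi_l$ come from
$S_{1,1}$, and multiplication by $z_0$ shows that $\Sigma_{a,b}$ increases with
$a$ and with $b$. Exchanging the factors of $X\times X$ replaces
$\bar F(u,\xi)$ by $\bar F(u+\xi,-\xi)$. This changes the part of lowest degree
in $\xi$ only by a sign. Hence $\Sigma_{a,b}=\Sigma_{b,a}$.

Put $c'=c+2m$, and fix an integer $e\geq c'/\eps$. Given $a,b$ as in the
statement, let
$$j=\left\lfloor\frac{a+b-e}{e+2c'}\right\rfloor.$$
For large $k$ we have $1\leq j\leq k/e$. So $a-jc'$ and $b-jc'$ are
nonnegative, and their sum is at least $(j+1)e$. We can therefore write
$j=j_1+j_2$, with $j_1,j_2\geq0$, so that
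$$a\geq j_1e+jc',\qquad b\geq j_2e+jc'.$$
Let $\sigma\in\Sigma_{e+c,c}$. Then $\sigma=\nu(F)=\nu(G)$ for some
$F\in S_{e+c,c}$ and $G\in S_{c,e+c}$. Multiply $F^{j_1}G^{j_2}$ by the
monomials in $\xi$ and $u$ all of whose exponents are less than $j$. These
monomials come from $S_{2mj,2mj}$, and so
$$j\sigma+\{0,\dots,j-1\}^{2m}\subset\Sigma_{a,b}.$$
These boxes are disjoint for distinct $\sigma$. If the $\xi$-degree of $\sigma$
is less than $\lfloor i/j\rfloor-m$, then every element of its box has
$\xi$-degree less than $i$. Hence (\ref{edge}) gives
$$N_{a,b}(i)\ \geq\ h(e)\,j^m\,\frac{\max\{i-(m+1)j,\,0\}^m}{m!}.$$
Here $j\leq k/e$, and $j$ differs from $(a+b)/(e+2c')$ by at most $2$. Also
$h(e)/(e+2c')^m$ tends to $d/m!$ as $e\to\infty$. The lemma follows on taking
first $e$ and then $k$ large. $\Box$

\medskip
We now combine different bidegrees on the join.

\begin{lemma}\label{count}
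Consider the pairs $\alpha,\beta\in\N^r$ such that
$k'=k-|\alpha|-|\beta|$ is positive. For each pair, let $i\mapsto b_i$ be any
bijection from $\{|\alpha|+1,\dots,k-|\beta|\}$ to $\{1,\dots,k'\}$. Then
$$\ell(k)\ \geq\ \sum_{\alpha,\beta}\ \sum_{i=|\alpha|+1}^{k-|\beta|}
N_{k'-b_i,\,b_i}(i).$$
\end{lemma}

\pf Near the point of $\Delta$ corresponding to $x$, the join is
$X\times X\times\C^*$, with last coordinate $\lambda=z_0(w)/z_0(v)$.
Trivialise $\cO_J(1)$ by $z_0(v)$. Then $F\in S_{a,b}$ becomes the function
$\lambda^bF$. The global sections $z_j(v)$ and $z_j(w)-z_j(v)$ of $\cO_J(1)$
become $z_j$ and $\eta_j=\lambda z'_j-z_j$. The functions
$u,z,\xi,\eta,\lambda-1$ are local coordinates on $J$, and
$$\cI=(\xi,\eta,\lambda-1),\qquad\{z=\eta=0\}=T\times T\times\C^*.$$

For each $\alpha,\beta,i$, choose a subspace
$W_{\alpha\beta i}\subset S_{k'-b_i,b_i}$ of dimension $N_{k'-b_i,b_i}(i)$
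which injects into $\C\{u,\xi\}/(\xi)^i$. A family of elements
$F_{\alpha\beta i}\in W_{\alpha\beta i}$ gives a global section of
$\cO_J(k)\otimes\cO_J/\cI^k$, with local expression
$$\Phi=\sum_{\alpha,\beta}z^\alpha\eta^\beta\sum_i\lambda^{b_i}
F_{\alpha\beta i}.$$
It is enough to show that $\Phi\notin\cI^k$ when the family is nonzero.

Suppose $\Phi\in\cI^k$. Among the pairs for which some $F_{\alpha\beta i}$ is
nonzero, choose one with $|\alpha|+|\beta|$ least. Taking the coefficient of
$z^\alpha\eta^\beta$ in $\Phi$, we get
\begin{equation}\label{rel}
\sum_i\lambda^{b_i}\bar F_{\alpha\beta i}(u,\xi)\ \in\
(\xi,\lambda-1)^{k-|\beta|}.
\end{equation}
Let $\xi^qu^p$ be the least monomial occurring in any of these
$\bar F_{\alpha\beta i}$. If $F_{\alpha\beta i}\neq 0$, then
$\bar F_{\alpha\beta i}\notin(\xi)^i$, and so $|q|<i\leq k-|\beta|$. Hence the
coefficient of $\xi^qu^p$ in (\ref{rel}) is a nonzero polynomial in $\lambda$
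with at most $k-|\beta|-|q|$ terms. By (\ref{rel}), it vanishes at $\lambda=1$
to order at least $k-|\beta|-|q|$. This contradicts the nonvanishing of the
Vandermonde determinant. $\Box$

\medskip
We can now finish the proof of \ref{main}. The sum in \ref{count} has
$O(k^{2r+1})$ terms. Only $O(\eps k^{2r+1})$ of them have $b_i<\eps k$ or
$k'-b_i<\eps k$. Applying \ref{transfer} to the others and summing over $i$, we
obtain, for large $k$,
$$\ell(k)\ \geq\ d\sum_{\alpha,\beta}\frac{(k-|\alpha|-|\beta|)^m}{m!}\cdot
\frac{(k-|\beta|)^{m+1}-|\alpha|^{m+1}}{(m+1)!}\ -\ O(\eps k^{2n+1}).$$
The implied constant does not depend on $\eps$. We evaluate the two parts of
this sum using
$$\sum_{\alpha\in\N^r,\ |\alpha|\leq s}\frac{(s-|\alpha|)^j}{j!}\ \sim\
\frac{s^{j+r}}{(j+r)!}.$$
In the first part, sum over $\alpha$ and then over $\beta$. Up to
$o(k^{2n+1})$, this gives
$$\sum_\beta\frac{(k-|\beta|)^{n+m+1}}{n!\,(m+1)!}\ \sim\
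\binom{n+m+1}{m+1}\frac{k^{2n+1}}{(2n+1)!}.$$
The second part is zero if $r=0$, and so is $\binom{n}{m+1}$. If $r>0$, sum
first over $\beta$. Up to $o(k^{2n+1})$, this gives
$$\int_0^k\frac{s^{r-1}}{(r-1)!}\cdot\frac{s^{m+1}}{(m+1)!}\cdot
\frac{(k-s)^n}{n!}\,ds\ =\ \binom{n}{m+1}\frac{k^{2n+1}}{(2n+1)!}.$$
Compare with \ref{upper}, and let $k\to\infty$ and then $\eps\to 0$. After
dividing by $d$, we find
$$d\ \geq\ \binom{n+m+1}{m+1}-\binom{n}{m+1}\ =\ \sum_{i=0}^m\binom{n+i}{m}.$$
For $m=n$, the middle expression is $\binom{2n+1}{n}$. $\Box$

\medskip
\noindent{\bf Proof of \ref{cor}}: A morphism $f$ from $X$ to an abelian variety
lifts to a holomorphic map from $\tX$ to a vector space. The lift is constant
on compact irreducible analytic subsets, so $\gamma(X)\geq\dim f(X)$. A Stein
space has no compact analytic subset of positive dimension. Neither has a
contractible $\tX$, since a power of $c_1(H)$ would be positive on its
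fundamental class. So $\gamma(X)=n$ in each case of a), and \ref{main} applies.
The last inequality in a) follows from $\binom{2s}{s}\geq 4^s/(2\sqrt s)$, with
$s=n+1$.

The bound in \ref{main} increases with $n$, so
$d\geq\binom{2m+1}{m}\geq 3^m$. The proof of \ref{main} applies to every
positive integer $m\leq\gamma(X)$. Taking $m=2$, we see that $\gamma(X)\geq 2$
implies $d\geq 3n(n+1)/2+1$. This proves b). $\Box$

\section{Varieties attaining the bound}

\noindent{\bf Proof of \ref{eq}}: The listed varieties have the stated degree.
Conversely, let $X$ be smooth, with $m=n$ and $d=\binom{2n+1}{n}$. We first show
that $K_X\cdot H^{n-1}\leq 0$.

Now $r=0$ and $T=X$. By \ref{count}, every permutation $i\mapsto b_i$ of
$\{1,\dots,k\}$ gives
\begin{equation}\label{perm}
\ell(k)\ \geq\ \sum_{i=1}^kN_{k-b_i,\,b_i}(i).
\end{equation}
Fix $0<\delta<1/10$, and choose the permutation so that
$b_i=\lfloor k/2\rfloor+i$ for $i\leq\delta k$. We estimate these first terms
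using global sections on $X\times X$.

Let $1\leq i\leq\delta k$, $b=b_i$ and $a=k-b$. Let $I$ be the ideal of the
diagonal of $X\times X$, and let $E$ be the exceptional divisor of its blow-up.
Since $I\otimes(H\boxtimes H)$ is globally generated, $(H^2\boxtimes H^2)(-E)$
is ample. The canonical bundle of the blow-up is $K_{X\times X}((n-1)E)$, and
$a,b\geq 2k/5-1$. So for large $k$, Kodaira vanishing shows that
$I^i\otimes(H^a\boxtimes H^b)$ and $H^a\boxtimes H^b$ have no higher cohomology.
The quotients $I^l/I^{l+1}=\mathrm{Sym}^l\Omega^1_X$ are vector bundles on the
diagonal, so a section modulo $I^i$ is determined by its germ at $(x,x)$. Hence
$$N_{a,b}(i)\ \geq\ \sum_{l=0}^{i-1}
\chi(X,\mathrm{Sym}^l\Omega^1_X\otimes H^k)
\ =\ \sum_{j=0}^n s_j\,\frac{i^{n+j}\,k^{n-j}}{(n+j)!\,(n-j)!}+O(k^{2n-1}).$$
The equality is Riemann--Roch on $\p(\Omega^1_X)$, with
$s_j=c_1(\cO_{\p(\Omega^1_X)}(1))^{n-1+j}\cdot H^{n-j}$. In particular, $s_0=d$
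and $s_1=K_X\cdot H^{n-1}$.

The term with $j=0$ is the main term in \ref{transfer}. Use \ref{transfer} for
the remaining indices in (\ref{perm}), as before, and compare with \ref{upper}.
We get
$$\frac{d^2}{(2n+1)!}\ \geq\ \frac{d}{n!\,(n+1)!}
+\sum_{j=1}^n\frac{s_j\,\delta^{n+j+1}}{(n+j+1)!\,(n-j)!}.$$
By hypothesis, the left side equals the first term on the right. Letting
$\delta\to 0$, we conclude that $K_X\cdot H^{n-1}\leq 0$.

No rational curve passes through $x$, since it would lift to a compact curve
through $\tx$. So $X$ is not uniruled, and $K_X$ is pseudoeffective by
\cite{BDPP}. As $K_X\cdot H^{n-1}\leq 0$, it is numerically trivial. By the
decomposition theorem \cite{Be}, a finite \'etale cover of $X$ is the product of
an abelian variety and a simply connected projective manifold. The second
factor is a point, because $\gamma(X)=n$.

Thus the rational Chern classes of $X$ vanish, and
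$$h^0(H)=\frac{1}{n!}\binom{2n+1}{n}.$$
This must be an integer, and it is at least $n+2$ because $X\neq\p^n$. For
$n=3$ it equals $35/6$, and for $n\geq 4$ it is less than $n+2$. Two cases
remain.

\medskip
\noindent{\bf Case 1:} $n=1$. Then $d=h^0(H)=3$, and $X$ is a plane cubic.

\medskip
\noindent{\bf Case 2:} $n=2$. Then $X$ is abelian or bielliptic, with $d=10$
and $h^0(H)=5$. So it lies in a $\p^4$. $\Box$

\begin{remark}\label{ex}
{\rm Both kinds of surfaces in \ref{eq} exist (see \cite{HM}, \cite{Se}). For
$m=1$, the bound in \ref{main} is attained by the elliptic scrolls of degree
$2n+1$ in $\p^{2n}$ (see \cite{Io}). If $A$ is an embedded abelian variety of
dimension $m$, then the Segre product $A\times\p^{n-m}$ has $\gamma=m$ and
degree $\binom{n}{m}\deg A$. So for fixed $m$, the least possible degree has
order exactly $n^m$.

We do not determine the least degree in the other cases with $m\geq2$. For
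$n=3$ and $m=2$, the bound is $19$, while the scroll of Ciliberto and Hulek
\cite{CH} in $\p^6$ has degree $21$. For $m=n$, take a smooth plane curve of
degree $e$ and genus at least $n$. Its $n$-th symmetric product has maximal
Albanese dimension, and has degree $e^n$ in the Chow embedding. So the least
degree of an $n$-fold with generically large fundamental group lies between
$4^n/\sqrt{n+1}$ and $(\sqrt{2n}+3)^n$.}
\end{remark}

\end{document}
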